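# Solutions of the focusing energy-critical wave equation with the compactness property are solitary waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the rigidity conjecture of Duyckaerts, Kenig and Merle in dimensions 3, 4 and 5: a nonzero solution of the focusing energy-critical wave equation whose trajectory is precompact modulo translations and dilations is a Lorentz transform of a stationary solution. No symmetry, size or nondegeneracy assumption is made. A double Duhamel argument shows that the energy outside a ball of radius $R$ is $O(1/R)$. This decay allows us to apply the self-similar monotonicity formula in both time directions, with the vertex sent to infinity.

## 1. Introduction

Let $N\in\{3,4,5\}$, $p=\frac{N+2}{N-2}$ and $k=\frac{N-2}{2}$. We consider real solutions of

$$\partial_t^2u-\Delta u=|u|^{p-1}u,\qquad \vec u(t)=(u,u_t)(t)\in\mathcal H:=\dot H^1\times L^2(\mathbb R^N).\tag{1.1}$$

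A maximal solution has the *compactness property* if there are $\lambda(t)>0$ and $x(t)\in\mathbb R^N$ such that

$$K=\Big\{\big(\lambda(t)^{k}u(t,x(t)+\lambda(t)\,\cdot),\ \lambda(t)^{k+1}u_t(t,x(t)+\lambda(t)\,\cdot)\big):t\in I_{\max}\Big\}$$

is precompact in $\mathcal H$. Examples are the *solitary waves*

$$Q_\ell(t,x)=Q\big((I-\ell\otimes\ell)^{-1/2}(x-t\ell)\big),\qquad |\ell|<1,\quad Q\in\dot H^1\setminus\{0\},\quad -\Delta Q=|Q|^{p-1}Q.$$

Duyckaerts, Kenig and Merle conjectured in [DKM4] that these and $0$ are the only examples. They call this the *rigidity conjecture for solutions with the compactness property*, and propose it as a step towards soliton resolution.

### Previous results

- Kenig and Merle [KM] showed that $0$ is the only such solution below the ground state.
- The conjecture holds for radial solutions [DKM1]. It also holds under a size restriction that forces $Q$ to be the ground state ([DKM2], as corrected in [DKM4]).
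- Every nonzero solution with the compactness property is global [DKM5]. Modulo symmetries, it approaches a solitary wave $Q_\ell$ along some sequence of times [DKM3].
- The strongest result we know is [DKM4, Theorem 1]. It proves the conjecture if this limiting $Q$ is *nondegenerate*, meaning that the kernel of $-\Delta-p|Q|^{p-1}$ is generated by the conformal group. The stationary solutions have not been classified, and nondegeneracy has been verified only for particular families.

The recent one-soliton resolution theorems of Chen, Holmer and Shen [CHS1, CHS2] assume the same nondegeneracy. Those papers also show that, in the presence of radiation, a soliton can change its shape forever. We have not had access to the three-dimensional preprint [P] and make no comparison with it.

### New results

**Theorem 1.** *Let $N\in\{3,4,5\}$. Every nonzero solution of (1.1) with the compactness property is a solitary wave.*

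This follows from a Liouville theorem that does not require compactness.

**Theorem 2.** *Let $N\in\{3,4,5\}$. Let $u$ be a solution of (1.1) on $\mathbb R\times\mathbb R^N$ that is bounded in $\mathcal H$ and satisfies*

$$\lim_{|t|\to\infty}\int_{|x|>\kappa|t|}|\nabla_{t,x}u(t,x)|^2\,dx=0\qquad\text{for every }\kappa>0.\tag{1.2}$$

*Then $u$ is independent of $t$.*

An immediate consequence is that bubbles at rest cannot collide elastically.

**Corollary 3.** *Let $u$ be a global solution. Suppose that, both as $t\to+\infty$ and as $t\to-\infty$, it has an expansion*

$$\vec u(t)=\sum_{j=1}^{J}\Big(\lambda_j(t)^{-k}Q_j\Big(\frac{\cdot-x_j(t)}{\lambda_j(t)}\Big),0\Big)+o_{\mathcal H}(1),\qquad \lambda_j(t)+|x_j(t)|=o(|t|),$$

*where $J$ and the $Q_j\in\dot H^1$ may differ at the two ends. Then $u$ is stationary.*

For radial solutions, statements of this type are central to the proofs of soliton resolution; see [DKM7, JL]. The hypothesis is needed at both ends, as the multi-bubbles of Jendrej and Martel [JM] show. We do not treat collisions of solitons with different velocities, and we do not prove soliton resolution.

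### Method

The starting point is the key idea of Dodson and Lawrie [DL], who study radial supercritical equations. A compact solution radiates in neither time direction, so it obeys both a forward and a backward Duhamel formula. When the two are combined, the contribution of the large core of the solution drops out. A dyadic bootstrap then gives more decay than scaling provides, and this decay feeds the rigidity argument. The double Duhamel trick itself goes back to [CKSTT], and exterior energy arguments to [DKM1, DKM2].

Sections 3 and 4 carry out this idea at the energy-critical level and without symmetry. In place of the radial Sobolev inequality, we use a formula expressing the outgoing and incoming projections as averages of dilations. In dimension 4 the exterior energy estimate fails [CKS]. This produces a pole, which we handle by an Osgood argument.

Section 5 turns the decay into rigidity. It uses the self-similar Lyapunov functional of [MZ, KM] (see also [DKM5, DJKM]) and a weighted flux estimate of Dafermos–Rodnianski type [DR].

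## 2. Notation and quoted results

Write $r=|x|$, $\partial u=(u_t,\nabla u)$ and $\Lambda u=x\cdot\nabla u+ku$. Let $\nabla_\perp$ be the part of the gradient tangent to spheres. Set

$$\mathfrak e=\tfrac12|\partial u|^2-\tfrac1{p+1}|u|^{p+1},\qquad \mathfrak m=|\partial u|^2+\frac{u^2}{r^2}+|u|^{p+1}.$$

The energy $E=\int\mathfrak e\,dx$ and the momentum $\int u_t\nabla u\,dx$ are conserved. Let $S(t)$ be the free wave group on $\mathcal H$. Inside a space-time norm, $S(t)\varphi$ means its first component. Put

$$D=\{(t,x):|x|>|t|\},\qquad \|v\|_{X(\Omega)}=\|1_\Omega v\|_{L^p_tL^{2p}_x}.$$

Fix a smooth radial function $\psi$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Implicit constants may depend on the solution $u$.

**(F1) Cauchy theory** [KT, KM], [DKM4, §2]. We have

$$\|\vec v\|_{L^\infty\mathcal H}+\|v\|_{L^pL^{2p}}\lesssim\|\vec v(0)\|_{\mathcal H}+\|\Box v\|_{L^1L^2},\qquad \Box=\partial_t^2-\Delta.$$

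Free waves satisfy $\|v\|_{L^{q_0}L^{r_0}}\lesssim\|\vec v(0)\|_{\dot H^{s_0}\times\dot H^{s_0-1}}$ whenever

$$2\le q_0,r_0<\infty,\qquad \frac2{q_0}+\frac{N-1}{r_0}\le\frac{N-1}2,\qquad \frac1{q_0}+\frac N{r_0}=\frac N2-s_0.$$

Solutions of (1.1) lie in $L^p_{\rm loc}L^{2p}$, obey finite speed of propagation, and depend continuously on their data on compact time intervals. Small data give global solutions whose $L^\infty\mathcal H$ and $L^pL^{2p}$ norms are $O(\|\vec u(0)\|_{\mathcal H})$.

Since $\Box u\in L^1_{\rm loc}L^2$, the local multiplier identities below hold in the sense of distributions, by mollification.

**(F2) Exterior Hardy and Sobolev inequalities.** For $v\in\dot H^1$ and $R>0$,

$$\int_{r>R}\frac{v^2}{r^2}+\frac1R\int_{r=R}v^2\,dS+\|v\|_{L^{p+1}(r>R)}^2\lesssim\int_{r>R}|\nabla v|^2.$$

In particular, (1.2) implies the same limit with $\mathfrak m$ as integrand.

**(F3) Radiation fields** (Friedlander's theory; see [DKM6, CL, LSW]). For $\varphi=(\varphi_0,\varphi_1)\in\mathcal H$ and $(s,\omega)\in\mathbb R\times\mathbb S^{N-1}$, define

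$$G[\varphi](s,\omega)=c_N\int_{\mathbb R}e^{i\nu s}\,|\nu|^{\frac{N-1}2}e^{-\frac{i\pi}4(N-1)\operatorname{sgn}\nu}\big(\hat\varphi_1(\nu\omega)-i\nu\hat\varphi_0(\nu\omega)\big)\,d\nu.\tag{2.1}$$

The constant $c_N$ is chosen so that $G:\mathcal H\to L^2(\mathbb R\times\mathbb S^{N-1})$ is an isometry. Let $H$ be the Hilbert transform in $s$, with symbol $-i\operatorname{sgn}\nu$. The free wave $v$ with data $\varphi$ satisfies

$$\lim_{t\to+\infty}\int_{r>|t|}|\partial v|^2=\|1_{s>0}G[\varphi]\|_2^2,\qquad \lim_{t\to-\infty}\int_{r>|t|}|\partial v|^2=\|1_{s<0}H^{N-1}G[\varphi]\|_2^2.\tag{2.2}$$

To check the conventions, write

$$v_t=c\iint e^{i\nu(x\cdot\omega-t)}\big(\hat\varphi_1(\nu\omega)-i\nu\hat\varphi_0(\nu\omega)\big)|\nu|^{N-1}\,d\nu\,d\omega$$

and apply stationary phase at $\omega=\pm x/r$. Up to a constant, $r^{(N-1)/2}v_t$ is asymptotic to $G[\varphi](r-t,x/r)$ as $t\to+\infty$. It is asymptotic to $((-H)^{N-1}G[\varphi])(-r-t,-x/r)$ as $t\to-\infty$.

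**(F4) Solutions with the compactness property.** A nonzero solution with the compactness property is global [DKM5, Theorem 1] and has $E>0$ [DKM4, Proposition 1.2]. A suitable Lorentz transform of it is a nonzero solution with the compactness property and zero momentum [DKM4, §§5–6]. These statements do not use nondegeneracy.

## 3. Linear estimates

### 3.1 Recovering the data from the two time directions

Identify $\varphi\in\mathcal H$ with $(\nabla\varphi_0,\varphi_1)\in L^2(\mathbb R^N;\mathbb R^{N+1})$. For $n\in\mathbb Z$ let

$$A_n=\{e^n\le|x|<e^{n+1}\},\qquad |\varphi|_n=\|(\nabla\varphi_0,\varphi_1)\|_{L^2(A_n)}.$$

We say that a bounded operator $M$ on $L^2$ has *rate* $\gamma>0$ if

$$\|1_{A_n}M1_{A_m}\|\lesssim e^{-\gamma|n-m|}\qquad(n,m\in\mathbb Z).$$

If two operators have rates $\gamma<\gamma'$, their product in either order has rate $\gamma$.

**Lemma 3.1.** *There are operators $P_\pm$ of rate $1/2$, and for $N=4$ an operator $M$ of rate $1/2$, which preserve $\mathcal H$ and have the following property. Let $\varphi,\Phi_+,\Phi_-\in\mathcal H$. Suppose that, for each sign, the energy of $S(t)(\varphi+\Phi_\pm)$ in $\{r>|t|\}$ tends to $0$ as $t\to\pm\infty$. Then*

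$$\varphi=-P_+\Phi_+-P_-\Phi_-\qquad\text{if }N=3,5,\tag{3.1}$$

$$(U_1-I)(\varphi+\Phi_+)=M(\Phi_+-\Phi_-)\qquad\text{if }N=4.\tag{3.2}$$

*Here $U_ag(x)=e^{aN/2}g(e^ax)$ is the unitary dilation on $L^2$.*

*Proof.* On $L^2(\mathbb R^N;\mathbb R^N\times\mathbb R)$ define

$$\mathcal Rg(x)=g(-x),\qquad \mathcal J(g',g_0)=\big(\nabla|\nabla|^{-1}g_0,\ \operatorname{div}|\nabla|^{-1}g'\big).$$

These operators and $U_a$ preserve $\mathcal H$. On $\mathcal H$ they read $\mathcal R\varphi=(-\varphi_0(-\cdot),\varphi_1(-\cdot))$ and $\mathcal J\varphi=(|\nabla|^{-1}\varphi_1,-|\nabla|\varphi_0)$. Write $\check g(s,\omega)=g(-s,\omega)$. From (2.1),

$$G[U_a\varphi](s,\omega)=e^{a/2}G[\varphi](e^as,\omega),\qquad G[\mathcal J\varphi]=HG[\varphi],\qquad G[(-\mathcal J)^{N-1}\mathcal R\varphi]=\check G[\varphi].\tag{3.3}$$

The Riesz transforms have kernels $O(|x-y|^{-N})$. The Hilbert–Schmidt bound for $|n-m|\ge2$ therefore shows that $\mathcal J$ has rate $N/2$. The same holds for any product of factors $\mathcal J$ and $\mathcal R$, since these are again Calderón–Zygmund operators, up to reflection.

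Next define

$$B=\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{U_a\,da}{\sinh(a/2)},\qquad B'=\frac1{2\pi}\int_{\mathbb R}\frac{U_a\,da}{\cosh(a/2)},$$

$$C=\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R}\Big(\coth\frac a2-\coth\frac{a-1}2\Big)U_a\,da.$$

In the variable $\log r$, the operator $U_a$ is a translation, with symbol $e^{ia\xi}$. Thus $B$, $B'$ and $C$ are convolutions, with the bounded symbols

$$i\tanh\pi\xi,\qquad \frac1{\cosh\pi\xi},\qquad i(1-e^{i\xi})\coth\pi\xi.$$

In particular $CB=U_1-I$. We have $1_{A_n}U_a1_{A_m}=0$ unless $|a-(m-n)|\le1$. The decay of the kernels then shows that $B$ and $B'$ have rate $1/2$ and that $C$ has rate $1$.

Use the same letters for the corresponding averages of the dilations $g\mapsto e^{a/2}g(e^as,\omega)$. They preserve the property of being supported in $s\ge0$, or in $s\le0$. Substituting $s'=\pm e^as$ in $Hg(s)=\frac1\pi\mathrm{p.v.}\int\frac{g(s')}{s-s'}ds'$ gives

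$$\operatorname{sgn}(s)\,Hg=-Bg+B'\check g.\tag{3.4}$$

Apply this to $g=HG[\varphi]$ and use $H^2=-I$ and (3.3). It follows that the operators

$$P_\pm=\tfrac12\Big(I\pm\big(B-B'(-\mathcal J)^{N-1}\mathcal R\big)\mathcal J\Big)$$

satisfy $G[P_\pm\varphi]=1_{\pm s>0}G[\varphi]$. They have rate $1/2$.

If $N$ is odd, then $H^{N-1}=\pm I$. By (2.2), the hypothesis says that $P_\pm(\varphi+\Phi_\pm)=0$. Adding these two identities gives (3.1).

If $N=4$, the hypothesis says that $g=G[\varphi+\Phi_+]$ is supported in $s\le0$ and that $HG[\varphi+\Phi_-]=0$ for $s<0$. Restricting (3.4) to $s<0$ gives

$$Bg=1_{s<0}Hg=1_{s<0}HG[\Phi_+-\Phi_-].$$

Hence $B(\varphi+\Phi_+)=P_-\mathcal J(\Phi_+-\Phi_-)$. Applying $C$ gives (3.2) with $M=CP_-\mathcal J$. ∎

### 3.2 Dispersion outside the light cone

**Lemma 3.2.** *Let $\delta=\frac2{15},\frac14,\frac8{35}$ for $N=3,4,5$ respectively, so that*

$$\delta<\tfrac12<p\delta.$$

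*If $\varphi\in\mathcal H$ is supported in $|x|\le R_0$ and $R\ge R_0$, then*

$$\|S(t)\varphi\|_{X(D\cap\{r\ge R\})}\lesssim(R_0/R)^\delta\|\varphi\|_{\mathcal H}.$$

*Proof.* By scaling and (F1), we may take $R_0=1$ and $R\ge3$. Consider the linear map

$$\mathcal T\varphi=1_{D\cap\{r\ge R\}}\,v,\qquad v=S(t)(\psi\varphi).$$

At time $t$, the function $\mathcal T\varphi$ is supported in the shell $|t|<r\le|t|+2$. It vanishes unless $|t|\ge R-2$.

Let $m\in\{1,2\}$ with $2m<N$. Let $\Gamma$ be a product of at most $m$ of the vector fields $\partial_{x_i}$ and $x_i\partial_{x_j}-x_j\partial_{x_i}$. Then $\Gamma v$ is a free wave with data supported in $r\le2$. For distributions with this support, the $H^{-1}$ and $\dot H^{-1}$ norms are equivalent. Hence

$$\|\Gamma v(t)\|_2\lesssim\|\varphi\|_{H^m\times H^{m-1}}.$$

So $(s,\omega)\mapsto|t|^{(N-1)/2}v(t,(|t|+s)\omega)$ is bounded in $H^m((0,2)\times\mathbb S^{N-1})$, uniformly for $|t|\ge1$. Sobolev embedding on this cylinder gives

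$$\|\mathcal T\varphi\|_{L^\infty L^{r_1}}\lesssim R^{-m(N-1)/N}\|\varphi\|_{H^m\times H^{m-1}},\qquad \frac1{r_1}=\frac12-\frac mN.\tag{3.5}$$

By (F1), we also have $\|\mathcal T\varphi\|_{L^{q_0}L^{r_0}}\lesssim\|\varphi\|_{H^{s_0}\times H^{s_0-1}}$ for the following exponents.

| $N$ | $m$ | $r_1$ | $(q_0,r_0,s_0)$ | $\theta$ |
|---|---|---|---|---|
| 3 | 1 | 6 | $(4,\,12,\,1)$ | $1/5$ |
| 4 | 1 | 4 | $(2,\,8,\,1)$ | $1/3$ |
| 5 | 2 | 10 | $(2,\,30/7,\,5/6)$ | $1/7$ |

Use complex interpolation, with weight $\theta$ on (3.5). It shows that $\mathcal T:H^1\times L^2\to L^pL^{2p}$ has norm $O(R^{-\theta m(N-1)/N})=O(R^{-\delta})$. For data supported in the unit ball, $\psi\varphi=\varphi$ and the $H^1\times L^2$ and $\mathcal H$ norms are equivalent. ∎

## 4. Decay from the double Duhamel formula

In this section and the next, $u$ satisfies the hypotheses of Theorem 2. Let

$$\varphi=\vec u(0),\qquad F=1_D|u|^{p-1}u.$$

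**Proposition 4.1.** *For all $R>0$,*

$$\int_{r>R}\mathfrak m(0,x)\,dx\lesssim R^{-1},\qquad \|1_{r>R}F\|_{L^1L^2}\lesssim R^{-1/2}.$$

*Proof.* **Step 1: the two Duhamel formulas.** For large $t_0$, the data $(1-\psi(4x/t_0))\vec u(t_0)$ are small in $\mathcal H$, by (1.2) and (F2). The corresponding small solution agrees with $u$ on $D\cap\{t\ge t_0\}$. The same argument applies for negative times. Hence $\|u\|_{X(D)}<\infty$ and $F\in L^1L^2$.

By finite speed of propagation, $u$ agrees on $D$ with the solution of $\Box v=F$, $\vec v(0)=\varphi$. As $t\to\pm\infty$, this solution is asymptotic in $\mathcal H$ to $S(t)(\varphi+\Phi_\pm)$, where

$$\Phi_\pm=\int_0^{\pm\infty}S(-t)(0,F(t))\,dt.$$

By (1.2), Lemma 3.1 applies to $\varphi,\Phi_+,\Phi_-$.

**Step 2: dyadic pieces.** Choose a smooth radial partition of unity $\chi_j(x)=\chi_0(e^{-j}x)\ge0$, $j\in\mathbb Z$, with $\chi_j$ supported in $e^{j-1}\le r\le e^{j+1}$. Put

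$$\Omega_j=D\cap\{e^{j-1}\le r\le e^{j+1}\},\qquad D^n=D\cap\{r\ge e^{n-1}\},\qquad b_j=\|u\|_{X(\Omega_j)}.$$

The $b_j$ are bounded, and $b_n\le\|u\|_{X(D^n)}\to0$ as $n\to\infty$.

Let $F_j=\chi_jF$. Define $\Phi^j_\pm$ as above with $F_j$ in place of $F$, and let $v_j$ solve $\Box v_j=F_j$ with zero data. Then $\|\Phi_\pm^j\|_{\mathcal H}\le b_j^p$, and $\Phi^j_\pm$ is supported in $r\le2e^{j+1}$. For $|t|\le e^{j+1}$, the function $v_j(t)$ is supported in the same ball. For $\pm t\ge e^{j+1}$, it equals $S(t)\Phi^j_\pm$. Therefore (F1) and Lemma 3.2 give, for any $\zeta\in\mathcal H$,

$$\|S(t)(\chi_m\zeta)\|_{X(D^n)}\lesssim e^{-\delta(n-m)_+}\|\chi_m\zeta\|_{\mathcal H},\qquad \|v_m\|_{X(D^n)}\lesssim e^{-\delta(n-m)_+}b_m^p.\tag{4.1}$$

Here $\chi_m\zeta=(\chi_m\zeta_0,\chi_m\zeta_1)$. The formula $\zeta_0(x)=-\int_0^\infty e^ax\cdot(\nabla\zeta_0)(e^ax)\,da$ and Minkowski's inequality give

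$$\|\chi_m\zeta\|_{\mathcal H}\lesssim\sum_{i\ge m-1}e^{-k(i-m)}|\zeta|_i.\tag{4.2}$$

Since $\delta<1/2$, we also have

$$\sum_{m\in\mathbb Z}e^{-\delta(n-m)_+}e^{-(m-j)_+/2}\lesssim e^{-\delta(n-j)}\qquad(j\le n).\tag{4.3}$$

Define

$$f_j=\begin{cases}b_j^p,&N=3,5,\\ b_j^3\log(e+1/b_j),&N=4,\end{cases}\qquad\qquad Y_n=\sum_{j\le n}e^{-\delta(n-j)}f_j,$$

with $f_j=0$ if $b_j=0$. Steps 3–5 prove that

$$|\varphi|_n\lesssim\sum_{j}e^{-(n-j)_+/2}f_j\qquad\text{for all }n,\tag{4.4}$$

$$b_{n+1}\lesssim Y_n\qquad\text{for all large }n.\tag{4.5}$$

These two estimates imply the proposition. Indeed, $f_{n+1}=o(1)\,b_{n+1}$, so (4.5) gives

$$Y_{n+1}=e^{-\delta}Y_n+f_{n+1}\le(e^{-\delta}+o(1))Y_n.$$

Thus $b_n\lesssim_\gamma e^{-\gamma n}$ for $n\ge0$ and every $\gamma<\delta$. Since $p\delta>1/2$, we obtain $\sum_je^{j/2}f_j<\infty$. This gives the bound on $F$. By (4.4) it also gives $|\varphi|_n\lesssim e^{-n/2}$, and the bound on $\mathfrak m(0)$ follows from (F2).

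**Step 3: dimensions 3 and 5.** By (3.1),

$$\varphi=\sum_j\varphi^j,\qquad \varphi^j=-P_+\Phi^j_+-P_-\Phi^j_-.$$

The operators $P_\pm$ have rate $1/2$, and $\Phi_\pm^j$ is supported in $r<e^{j+2}$. Hence $|\varphi^j|_n\lesssim e^{-(n-j)_+/2}f_j$, which proves (4.4).

By (4.2), $\|\chi_m\varphi^j\|_{\mathcal H}\lesssim e^{-(m-j)_+/2}f_j$. Then (4.1) and (4.3) give

$$\|S(t)\varphi^j+v_j\|_{X(D^{n+1})}\lesssim e^{-\delta(n-j)}f_j\qquad(j\le n).$$

We estimate the terms with $j>n$ together, using (F1), the boundedness of $P_\pm$, and $\|\sum_{j>n}F_j\|_{L^1L^2}\le\|u\|_{X(D^{n+1})}^p$. The result is

$$\|u\|_{X(D^{n+1})}\lesssim Y_n+\|u\|_{X(D^{n+1})}^p.$$

For large $n$ the last term can be absorbed. This proves (4.5).

**Step 4: proof of (4.4) in dimension 4.** We first show that

$$|\Phi^j_\pm|_m\lesssim b_j^2\,e^{-\frac34\delta(j-m)}\qquad(m\le j+1).\tag{4.6}$$

Take the plus sign. Let $g\in L^2(A_m)$ have norm one, and let $v=S(t)(0,g)$. The pairings of $g$ with the $N+1$ components of $\Phi^j_+$ are the integrals

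$$\iint_{r>t>0}\chi_ju^3\,\partial_\alpha v\,dx\,dt,\qquad \partial_\alpha\in\{\partial_t,\partial_{x_1},\dots,\partial_{x_4}\}.$$

Integrate by parts. There is no term at $t=0$, because $v(0)=0$. Since $\vec u$ is bounded in $\mathcal H$, the interior term is at most

$$C\iint_{\Omega_j}u^2\Big(|\partial u|+\frac{|u|}r\Big)|v|\lesssim b_j^2\|v\|_{X(\Omega_j)}.$$

For the term on the cone $r=t$, integration in $r$ gives, for $h=u$ and for $h=v$,

$$\int_0^\infty\!\!\int_{r=t}\chi_jh^4\,dS\,dt\le\iint_{r>t>0}|\partial_r(\chi_jh^4)|\lesssim\|h\|_{X(\Omega_j)}^3\|\vec h\|_{L^\infty\mathcal H}.$$

By Hölder's inequality, the cone term is therefore $O\big(b_j^{9/4}\|v\|_{X(\Omega_j)}^{3/4}\big)$. Lemma 3.2 and (F1) give $\|v\|_{X(\Omega_j)}\lesssim e^{-\delta(j-m)}$, and (4.6) follows.

We also have $|\Phi_\pm^j|_m\le b_j^3$, and $|\Phi^j_\pm|_m=0$ for $m>j+1$. Summing the smaller of the two bounds gives

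$$\sum_m|\Phi^j_\pm|_m\lesssim b_j^3\log(e+1/b_j)=f_j.\tag{4.7}$$

For any $\zeta\in\mathcal H$ we have $|U_1\zeta|_i=|\zeta|_{i+1}$, and $|\zeta|_i\to0$ as $i\to\infty$. Hence $|\zeta|_n\le\sum_{i\ge n}|(U_1-I)\zeta|_i$. Apply this to $\zeta=\varphi+\Phi_+$ and use (3.2):

$$|\varphi|_n\lesssim\sum_me^{-(n-m)_+/2}\big(|\Phi_+|_m+|\Phi_-|_m\big).$$

Now write $\Phi_\pm=\sum_j\Phi^j_\pm$. Only $m\le j+1$ contributes to the $j$-th term, so (4.7) gives (4.4).

**Step 5: proof of (4.5) in dimension 4.** By finite speed of propagation, $S(t)(\chi_m\varphi)$ and $v_m$ vanish on $\Omega_n$ when $m\ge n+3$. So (4.1) gives

$$b_n\lesssim\sum_{m\le n+2}e^{-\delta(n-m)}\big(\|\chi_m\varphi\|_{\mathcal H}+b_m^3\big).\tag{4.8}$$

The sequence $\|\chi_m\varphi\|_{\mathcal H}$ is in $\ell^2$, by (4.2). Minkowski's inequality gives $\sum_mb_m^6\lesssim\|u\|_{X(D)}^6$. Hence (4.8) and Young's inequality show that

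$$\sum_nb_n^2<\infty.\tag{4.9}$$

In particular $Z_n:=\sum_{j>n}f_j$ is finite and tends to $0$. Inserting (4.2) and (4.4) into (4.8), and using (4.3), we obtain

$$b_{n+1}\lesssim Y_n+Z_n.\tag{4.10}$$

It remains to show that $Z_n\le Y_n$ for large $n$. Let $\eta=(1-e^{-\delta})/2$. By (4.10), there is $n_0$ such that $f_{n+1}\le\frac\eta2(Y_n+Z_n)$ for $n\ge n_0$. Suppose that $Y_n<Z_n$ for some $n\ge n_0$. Then $f_{n+1}\le\eta Z_n$, and

$$Y_{n+1}<(e^{-\delta}+\eta)Z_n=(1-\eta)Z_n\le Z_{n+1}.$$

By induction these inequalities hold for all later $n$. In particular, $b_{n+1}\lesssim Z_{n+1}$.

The function $\beta(z)=z\log(e+1/z)$ is increasing, and $\beta(cz)\le c\beta(z)$ for $c\ge1$. Thus

$$Z_n-Z_{n+1}=b_{n+1}^2\beta(b_{n+1})\lesssim b_{n+1}^2\beta(Z_{n+1}),\qquad\text{so}\qquad\int_{Z_{n+1}}^{Z_n}\frac{dz}{\beta(z)}\lesssim b_{n+1}^2.$$

Sum over $n$. Since $0<Z_n\to0$, (4.9) shows that $1/\beta$ is integrable at $0$, which is false. Hence $Z_n\le Y_n$ for $n\ge n_0$, and (4.10) gives (4.5). ∎

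## 5. From decay to stationarity

### 5.1 Flux through distant cones

Let $L=\partial_t+\partial_r$ and $\underline L=\partial_t-\partial_r$.

**Lemma 5.1.** *For $R\ge1$,*

$$\sup_{t\ge0}\int_{r>t+R}|\partial u|^2dx+\int_0^\infty\!\!\int_{r=t+R}\Big[|\nabla_\perp u|^2+\Big(\frac rR\Big)^{1/2}\Big((Lu)^2+\frac{u^2}{r^2}\Big)\Big]dS\,dt\lesssim\frac1R.$$

*Proof.* In the region $r>t+R$ we have $\Box u=F$. The linear energy estimate there, together with Proposition 4.1, bounds the supremum and the $\nabla_\perp u$ term.

For the weighted terms, put $V=r^{(N-1)/2}u$ and

$$\mathsf a=\int_{\mathbb S^{N-1}}(LV)^2d\omega,\qquad \mathsf b=\int_{\mathbb S^{N-1}}\Big(|\nabla_\omega V|^2+\tfrac{(N-1)(N-3)}4V^2\Big)d\omega.$$

Multiplying the equation for $V$ by $2r^{1/2}LV$ gives

$$\underline L(r^{1/2}\mathsf a)+L(r^{-3/2}\mathsf b)+\tfrac12r^{-1/2}\mathsf a+\tfrac32r^{-5/2}\mathsf b=2r^{N/2}\int_{\mathbb S^{N-1}}F\,LV\,d\omega.$$

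Therefore $I(t)=\int_{t+R}^\infty(r^{1/2}\mathsf a+r^{-3/2}\mathsf b)\,dr$ satisfies

$$I'(t)+2\,r^{1/2}\mathsf a\big|_{r=t+R}\le2I(t)^{1/2}\|r^{1/4}F(t)\|_{L^2(r>R)}.$$

Proposition 4.1, summed over dyadic annuli, gives $I(0)+\|1_{r>R}\,r^{1/4}F\|_{L^1L^2}^2\lesssim R^{-1/2}$. Hence

$$\int_0^\infty r^{1/2}\mathsf a\big|_{r=t+R}\,dt\lesssim R^{-1/2}.$$

This is an estimate for the linear equation $\Box u=F$. It is justified by approximating the data and $F$ by smooth compactly supported functions.

Now let $g(r,\omega)=V(r-R,r\omega)$, so that $g_r=LV$. Hardy's inequality gives

$$\int_R^\infty r^{-3/2}g^2\,dr\lesssim R^{-1/2}g(R,\omega)^2+\int_R^\infty r^{1/2}g_r^2\,dr.$$

By (F2) and Proposition 4.1, $\int g(R,\omega)^2d\omega=\int_{r=R}u(0)^2dS\lesssim1$. This bounds the $u^2/r^2$ term. The $Lu$ term follows from $r^{(N-1)/2}Lu=LV-\frac{N-1}{2r}V$. ∎

### 5.2 The self-similar functional with a distant vertex

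**Lemma 5.2.** *For $T\ge1$,*

$$\int_{-T}^T\int_{r<T}\big|(2T+|t|)\operatorname{sgn}(t)\,u_t+\Lambda u\big|^2dx\,dt\lesssim T^2.\tag{5.1}$$

*Proof.* For $t\ge0$ set

$$\tau=t+2T,\qquad \sigma=\log\tau,\qquad y=x/\tau,\qquad w(\sigma,y)=\tau^ku(t,x).$$

Let $\rho=(1-|y|^2)^{-1/2}$ and $\mathbf A=I-y\otimes y$. For $|y|<1$, equation (1.1) becomes

$$w_{\sigma\sigma}-2y\cdot\nabla w_\sigma-(N-1)w_\sigma=\rho^{-1}\operatorname{div}(\rho\mathbf A\nabla w)-k(k+1)w+|w|^{p-1}w.$$

Define

$$h=\tfrac12\big(w_\sigma^2+\nabla w\cdot\mathbf A\nabla w+k(k+1)w^2\big)-\tfrac1{p+1}|w|^{p+1}.$$

Multiply the equation by $\rho w_\sigma$ and use $\rho+y\cdot\nabla\rho=\rho^3$. This gives

$$\partial_\sigma(\rho h)+\rho^3w_\sigma^2=\operatorname{div}\big(\rho w_\sigma(\mathbf A\nabla w+yw_\sigma)\big).\tag{5.2}$$

In the original variables, $w_\sigma^2\,dy=(u_t+\Lambda u/\tau)^2dx$ and

$$h\,dy=\Big(\mathfrak e+\frac{u_t\Lambda u}\tau+\frac{(\Lambda u)^2-(x\cdot\nabla u)^2+k(k+1)u^2}{2\tau^2}\Big)dx.\tag{5.3}$$

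The second term in the bracket is $O(|y|\mathfrak m)$, and the third is $O(|y|^2\mathfrak m)$.

Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Below, $\vartheta$ and $\vartheta'$ are evaluated at $(\tau-r)/T$. Thus $\vartheta=1$ for $r\le t+T$, and $\vartheta=0$ for $r\ge t+\frac32T$. Put $\mathcal E(t)=\int\vartheta\rho h\,dy$. By (5.2),

$$\frac{d\mathcal E}{d\sigma}+\int\vartheta\rho^3w_\sigma^2\,dy=\frac\tau T\int\vartheta'\rho\Big[(1-|y|)h+(1-|y|^2)w_\sigma\,\partial_{|y|}w+|y|w_\sigma^2\Big]dy.\tag{5.4}$$

*The error term.* On the support of $\vartheta'$ we have $r\simeq\tau$, $1-|y|\simeq T/\tau$ and $\rho\simeq(\tau/T)^{1/2}$. The nonlinear part of $h$ contributes a nonpositive amount, which we discard. We also have

$$\nabla w\cdot\mathbf A\nabla w=(1-|y|^2)(\partial_{|y|}w)^2+|\nabla_\perp w|^2,\qquad u_t+\frac{\Lambda u}\tau=Lu-(1-|y|)u_r+\frac{ku}\tau.$$

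Since $d\sigma=dt/\tau$, the integral of the right side of (5.4) over any interval is at most

$$\frac CT\int_0^\infty\!\!\int_{T\le r-t\le\frac32T}\Big[\Big(\frac\tau T\Big)^{1/2}\Big((Lu)^2+\frac{u^2}{r^2}\Big)+|\nabla_\perp u|^2+\Big(\frac T\tau\Big)^{3/2}u_r^2\Big]dx\,dt\lesssim\frac1T.\tag{5.5}$$

For the first two terms we integrated Lemma 5.1 over $R\in[T,\frac32T]$. For the last we used the supremum in that lemma and $\int_0^\infty(T/\tau)^{3/2}dt\lesssim T$.

*The initial value.* At $t=0$ we have $|y|\le3/4$ on the support of $\vartheta$, and $|\vartheta\rho-1|\lesssim\min(1,r^2/T^2)$. By Proposition 4.1,

$$\int\min\Big(1,\frac{r^2}{T^2}\Big)\mathfrak m(0)\,dx=\frac2{T^2}\int_0^TR\int_{r>R}\mathfrak m(0)\,dx\,dR\lesssim\frac1T.$$

So (5.3) gives

$$\mathcal E(0)=E+\mathcal Z_T+O(1/T),\qquad \mathcal Z_T=\frac1{2T}\int\vartheta\rho\,u_t\Lambda u\,dx\Big|_{t=0}.\tag{5.6}$$

*The final value.* We claim that, for fixed $T$,

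$$\liminf_{t\to\infty}\mathcal E(t)\ge E.\tag{5.7}$$

On $|y|\le1/2$ we have $\vartheta=1$ and $\rho h\,dy=(\mathfrak e+O(|y|\mathfrak m))\,dx$. By (1.2) and the boundedness of $\int\mathfrak m\,dx$, the contribution of this region tends to $E$.

For the remaining region, let $S_r$ be the sphere of radius $r$ and let $q=\frac{2(N-1)}{N-2}$. Since $2(q-1)=p+1$, integration along rays gives

$$\int_{S_r}|u|^q\,dS\le q\int_{|x|>r}|u|^{q-1}|\nabla u|\,dx\lesssim\int_{|x|>r}\mathfrak m\,dx.$$

The Gagliardo–Nirenberg inequality on the sphere reads

$$\int_{S_r}|u|^{p+1}\lesssim\Big(\int_{S_r}|u|^q\Big)^{\frac2{N-1}}\int_{S_r}\Big(|\nabla_\perp u|^2+\frac{u^2}{r^2}\Big).$$

By (1.2), the first factor on the right tends to $0$ as $t\to\infty$, uniformly for $r\ge\tau/2$. Moreover,

$$h\ge\tfrac12\big(|\nabla_\perp w|^2+k(k+1)w^2\big)-\tfrac1{p+1}|w|^{p+1}.$$

So, for large $t$, the integral of $h$ over almost every sphere with radius in $\frac12<|y|<1$ is nonnegative. The weight $\vartheta\rho$ is radial and nonnegative, and (5.7) follows.

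*Conclusion.* Integrate (5.4) and use (5.5)–(5.7):

$$\int_0^\infty\!\!\int\vartheta\rho^3\,\frac{(\tau u_t+\Lambda u)^2}{\tau^3}\,dx\,dt\le\mathcal Z_T+\frac CT.$$

The solution $u(-t,x)$ also satisfies the hypotheses of Theorem 2. For it, the same inequality holds with $-\mathcal Z_T$ in place of $\mathcal Z_T$. When we add the two inequalities, these terms cancel. On $\{0\le t\le T,\ r<T\}$ we have $\vartheta\rho^3\ge1$ and $\tau\le3T$. This gives (5.1). ∎

### 5.3 Proof of Theorem 2

Divide (5.1) by $T^2$ and let $T\to\infty$. The integrand converges almost everywhere to $4u_t^2$. By Fatou's lemma,

$$u_t\in L^2(\mathbb R\times\mathbb R^N).\tag{5.8}$$

Using (5.8) in (5.1), we also obtain

$$\|\Lambda u\|_{L^2(|t|<T,\ r<T)}\lesssim T\qquad(T\ge1).\tag{5.9}$$

We now use the virial identity

$$\partial_t(u_t\Lambda u)=-u_t^2+\operatorname{div}\mathbf j,\qquad \mathbf j=\Lambda u\,\nabla u+x\Big(\tfrac12u_t^2-\tfrac12|\nabla u|^2+\tfrac1{p+1}|u|^{p+1}\Big).$$

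Note that $|\mathbf j|\lesssim r\,\mathfrak m$. Fix $A\ge4$. Test the identity against $\psi(t/T)\psi(x/AT)$, where $\psi$ also denotes a one-dimensional cutoff of the same form. This gives

$$\Big|\iint\psi\Big(\frac tT\Big)\psi\Big(\frac x{AT}\Big)u_t^2\Big|\lesssim\frac1T\|u_t\|_{L^2(|t|\ge T)}\|\Lambda u\|_{L^2(|t|\le2T,\ r\le2AT)}+\int_{-2T}^{2T}\int_{r\ge AT}\mathfrak m.$$

By (5.9), the first term on the right is $O\big(A\|u_t\|_{L^2(|t|\ge T)}\big)$. By (5.8), it tends to $0$ as $T\to\infty$.

In the second term, $r\ge|t|+AT/2$. Lemma 5.1, used in both time directions, and (F2) bound this term by $CT/(AT)=C/A$, with $C$ independent of $A$ and $T$.

Letting $T\to\infty$ gives $\iint u_t^2\le C/A$. Since $A$ is arbitrary, $u_t\equiv0$. ∎

## 6. Proof of Theorem 1

By (F4), we may assume that $u$ is global, with $E>0$ and zero momentum. We must show that it is stationary. It is bounded in $\mathcal H$, so by Theorem 2 it suffices to verify (1.2). Since $K$ is precompact, (1.2) follows from

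$$\lambda(t)=o(|t|)\quad\text{and}\quad x(t)=o(|t|)\qquad\text{as }|t|\to\infty.$$

The arguments for these two facts are standard, and we include them for completeness. We treat $t\to+\infty$.

**The scale.** Suppose that $t_n\to\infty$ and $\lambda_n:=\lambda(t_n)\ge ct_n$ for some $c>0$. Let

$$u_n(t,x)=\lambda_n^ku\big(t_n+\lambda_nt,\ x(t_n)+\lambda_nx\big).$$

Along a subsequence, $-t_n/\lambda_n\to t_*\in\mathbb R$, and $\vec u_n(0)$ converges in $\mathcal H$ to the data of a maximal solution $U$. This solution has energy $E>0$, so $\vec U(t)$ never vanishes. By (F1), $\vec u_n\to\vec U$ in $\mathcal H$, locally uniformly on the lifespan of $U$.

For fixed $t$, each $\vec u_n(t)$ is a translate and dilate of an element of $K$. The translation and dilation parameters stay in a compact subset of $\mathbb R^N\times(0,\infty)$, since otherwise a subsequence would converge weakly to $0$. Hence $\vec U(t)$ is a translate and dilate of an element of $\overline K$. So $U$ has the compactness property, and it is global by (F4).

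It follows that $\vec u_n(-t_n/\lambda_n)\to\vec U(t_*)\ne0$. But $\vec u_n(-t_n/\lambda_n)$ is a translate of $\vec u(0)$ rescaled by $\lambda_n\to\infty$, so it converges weakly to $0$. This contradiction shows that $\lambda(t)=o(t)$.

**The centre.** Small data theory and finite speed of propagation give

$$\lim_{R\to\infty}\ \sup_t\int_{r>|t|+R}\mathfrak m\,dx=0.\tag{6.1}$$

Since $0\notin\overline K$, some ball $|x-x(t)|\le C\lambda(t)$ carries a fixed positive amount of $\mathfrak m$. By (6.1), $|x(t)|\le t+o(t)$.

For large $T$ and $0\le t\le T$, let

$$\mathcal X(t)=\int x\,\psi\Big(\frac x{2T}\Big)\mathfrak e(t,x)\,dx.$$

We have $\partial_t\mathfrak e=\operatorname{div}(u_t\nabla u)$, and the momentum vanishes. By (6.1),

$$|\mathcal X'(t)|\lesssim\int_{r\ge2T}\mathfrak m\,dx=o(1)\qquad\text{as }T\to\infty,\text{ uniformly on }[0,T].$$

Dominated convergence gives $\mathcal X(0)=o(T)$. Precompactness of $K$, together with $\lambda(T)=o(T)$ and $|x(T)|\le T+o(T)$, gives $\mathcal X(T)=E\,x(T)+o(T)$. Since $E>0$, we conclude that $x(T)=o(T)$.

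Theorem 2 now shows that $u$ is stationary. Undoing the Lorentz transform, the original solution is a solitary wave. ∎
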